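\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\DeclareMathOperator{\tr}{tr}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\cM}{\mathcal M}
\newcommand{\cL}{\mathcal L}

\title[Existential embeddings of free group factors]{Packing estimates and existential embeddings of free group factors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 46L10; Secondary 46L54, 60B20, 03C66}
\keywords{Free group factor, matrix ultraproduct, existential embedding, random matrix, overlap gap}

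\begin{document}

\begin{abstract}
We prove that no embedding of a free group factor into a tracial
ultraproduct of matrix algebras is existential. The obstruction is the
pigeonhole principle. For \(M=L(\F_\infty)\) and every \(\delta>0\), we
construct a polynomial map from the unitary group of \(M\) to a fixed ball
in a fixed power of \(M\) that sends unitaries at projective distance at
least \(\delta\) to points a fixed distance apart. No matrix algebra
carries such a map when \(\delta\) is small. We also give polynomials with
random matrix coefficients whose maxima over the unitary group exceed the
corresponding suprema in \(M\) by an arbitrarily large factor.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Random matrices entered the study of free group factors with Voiculescu's
asymptotic freeness theorem \cite{Voi91}. Many of their applications follow
one pattern. If \(S\) is a free semicircular family, then a tuple \(Y\) in
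\(W^*(S)\) is a limit of polynomials in \(S\). Hence any relations between
\(S\) and \(Y\) have approximate solutions when \(S\) is replaced by random
matrices, and finite-dimensional volume estimates restrict the relations
that can occur. This pattern lies behind the absence of Cartan subalgebras
\cite{Voi96} and Hayes's approach to the Peterson--Thom conjecture
\cite{Hayes}. Recently Huang, Kudaybergenov, Sukochev and Yan \cite{HKSY}
combined it with a packing estimate for polynomial gradients. They obtained
a rank identity for every finite system of relations over \(S\), and
deduced that the first \(L^2\)-Betti number of \(L(\F_n)\) is infinite.

It is natural to ask whether the passage to matrices loses information. Is
there a matrix model, random or not, in which the only solvable systems are
those that can be solved approximately in the free group factor itself? We
prove that there is no such model.

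An inclusion \(M\subset\cM\) of tracial von Neumann algebras is
\emph{existential} if, for all finite tuples \(x\) in \(M\) and \(z\) in
the unit ball of \(\cM\), there are tuples \(z_n\) in the unit ball of
\(M\) such that \((x,z_n)\to(x,z)\) in \(*\)-distribution. A
\(\mathrm{II}_1\) factor is \emph{pseudomatricial} if one of its
ultrapowers is isomorphic to a tracial ultraproduct of matrix algebras.
Peterson proved that free group factors are not pseudomatricial, and that a
pseudomatricial factor cannot embed existentially into an ultrapower of a
free group factor \cite{Peterson}. The question above concerns the opposite
direction. It is recorded as open in \cite{Peterson}, with a reference to a
problem list of Kunnawalkam Elayavalli. Related conjectures on random
embeddings are proposed in \cite{HJK}.

\begin{theorem}\label{thm:main}
Let \(M=L(\F_n)\) with \(2\le n\le\infty\), or let \(M\) be the free
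product of two \(\mathrm{II}_1\) factors with separable preduals. Then no
embedding of \(M\) into a pseudomatricial factor is existential. In
particular, no embedding of \(M\) into a matrix ultraproduct is
existential.
\end{theorem}

The theorem applies to the embeddings defined by independent Haar unitaries
or Gaussian matrices, and to every other choice of microstates. It holds
because the simplest packing estimate for matrices is false in free group
factors. For unitaries \(u,v\) and a tuple \(z=(z_1,\ldots,z_m)\) in a
tracial von Neumann algebra, put
\[
 d(u,v)=\min_{|\lambda|=1}\|u-\lambda v\|_2,\qquad
 |z|_1=\frac1m\sum_{j=1}^m\|z_j\|_1,
\]
where \(\|x\|_1=\tau(|x|)\). Fix \(p\ge2\), and let \(W\) be the set of the
\(16^p\) sequences \(g=(g_1,\ldots,g_{2p})\) in the four letters
\(a,a^*,b,b^*\). Given unitaries \(a,b\) and a family
\(c=(c_{j,g})_{1\le j\le m,\,g\in W}\), define
\begin{equation}\label{eq:H}
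 f_g(u)=g_1ug_2u^*\cdots g_{2p-1}ug_{2p}u^*,\qquad
 H_j(u)=4^{-p}\sum_{g\in W}c_{j,g}f_g(u).
\end{equation}
Write \(f=(f_g)_g\) and \(H=(H_1,\ldots,H_m)\). Both maps are unchanged
when \(u\) is multiplied by a scalar of modulus one.

\begin{theorem}\label{thm:sep}
There are absolute constants \(m_0,p_0,R\) with the following property. Let
\(p\ge p_0\) and \(m\ge1\). Let \(a,b\) be Haar unitaries and \(c_{j,g}\)
standard circular elements, all \(*\)-free. Let \(M=Q*W^*(a,b,c)\), where
\(Q\) is a tracial von Neumann algebra whose finite tuples admit matricial
microstates. Then the following hold for all \(u,v\in U(M)\).
\begin{enumerate}
\item[(i)] \(|H(u)|_1\le R\).
\item[(ii)] If \(m\ge m_0\) and \(d(u,v)>40/\sqrt p\), then
\(|H(u)-H(v)|_1\ge1/40\).
\end{enumerate}
\end{theorem}

The unitaries \(u,v\) may depend on the coefficients in an arbitrary way.
The resolution \(40/\sqrt p\) tends to zero, while the number of outputs,
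their size, and their separation stay fixed. For large \(p\), a comparison
of volumes shows that (i) and (ii) cannot both hold in a matrix algebra of
size at least two, whatever the coefficients are.

For random coefficients the discrepancy already appears in the maximum of a
single polynomial. By a Ginibre matrix we mean a \(k\times k\) matrix of
independent centered complex Gaussian entries of variance \(1/k\). We write
\(\tr\) for the normalized trace.

\begin{theorem}\label{thm:glass}
Let \(m=1\), and let \(H^{(k)}\) be the map \eqref{eq:H} whose coefficients
are independent Haar unitary and Ginibre matrices of size \(k\). There is
an absolute constant \(\gamma>0\) such that, for all sufficiently large
\(p\),
\[
 \lim_{k\to\infty}\Prob\Big(\max_{u\in U(k)}\Re\tr H^{(k)}(u)
     \ge\gamma\sqrt{\log p}\Big)=1,
 \qquad \sup_{u\in U(M)}\Re\tau(H(u))\le R,
\]
where \(M\) is as in Theorem~\ref{thm:sep}.
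\end{theorem}

The main step is a union bound whose cost does not grow with \(p\).
Counting unitary matrices at scale \(p^{-1/2}\) costs \(k^2\log p\) in the
exponent, and Theorem~\ref{thm:glass} shows that this loss is real. A
unitary in \(M\), however, depends continuously on the circular family. We
replace \(c\) by correlated copies indexed by the leaves of a binary tree,
and use continuity to prescribe the distances between the resulting copies
of the unitary. These copies are close enough to be specified at a bounded
cost per leaf. They are also far enough apart for the Gaussian sums
\eqref{eq:H} to be nearly independent.

This is a form of the overlap gap method. Gamarnik and Sudan \cite{GS}
introduced it to disprove a conjecture of Hatami, Lov\'asz and Szegedy
\cite{HLS} on random regular graphs, and Theorem~\ref{thm:main} is an
operator algebraic counterpart of their result. The use of many copies goes
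back to Rahman and Vir\'ag \cite{RV}. Trees of correlated copies with
prescribed overlaps were introduced for spin glasses by Huang and Sellke
\cite{HS}. Solutions that exist by counting but elude stable algorithms
occur in the number partitioning problem \cite{GK}, and the map \(H\) is a
random projection in the manner of Johnson and Lindenstrauss \cite{JL}. To
bring these ideas to free group factors we use the words \(f_g\), whose
inner products are controlled for all unitaries by a spectral gap. We then
treat collisions of \(H\), which exist for all matrix coefficients.

Section~\ref{sec:packing} contains the packing estimates.
Sections~\ref{sec:words} and~\ref{sec:gauss} give the estimates for the
words and for the Gaussian sums. The two parts of Theorem~\ref{thm:sep} are
proved in Sections~\ref{sec:copies} and~\ref{sec:sep}.
Theorem~\ref{thm:main} follows in Section~\ref{sec:exist}, and
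Theorem~\ref{thm:glass} in Section~\ref{sec:glass}. Logarithms are natural,
and \(C_1,C_2,\ldots\) denote absolute constants.

\section{Packing estimates for unitary groups}\label{sec:packing}
Call a set \(t\)-separated when any two of its points are at distance at
least \(t\). In a real normed space of dimension \(n\), comparison of
volumes shows that a \(t\)-separated subset of a ball of radius \(r\) has
at most
\begin{equation}\label{eq:volume}
 (1+2r/t)^n
\end{equation}
points. We give \(U(k)\) the pseudometric \(d\), and assume \(k\ge2\).

\begin{lemma}\label{lem:pack}
A \(t\)-separated subset of a ball of radius \(r\) in \(U(k)\) has at most
\((1+2r/t)^{2k^2}\) points. There is an absolute constant \(\gamma_0>0\)
such that, for \(0<\delta\le\gamma_0\), the group \(U(k)\) contains a
\(\delta\)-separated set with at least \((\gamma_0/\delta)^{k^2/2}\)
points.
\end{lemma}

\begin{proof}
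After multiplication by scalars, the points of the first set lie in a
\(\|\cdot\|_2\)-ball of radius \(r\) and are \(t\)-separated for
\(\|\cdot\|_2\). Apply \eqref{eq:volume}.

For the second assertion put \(n=k^2-1\). Let \(X\) be the Gaussian vector
with covariance \(k^{-2}I\) in the space of traceless self-adjoint
matrices, normed by \(\|\cdot\|_2\). This is the traceless part of a
normalized GUE matrix, so \(\Prob(\|X\|\le C)\ge1/2\) for an absolute
constant \(C\). Bounding the density by its maximum shows that a ball of
radius \(t\) has probability at most
\[
 (k^2/2\pi)^{n/2}(2\pi e/n)^{n/2}t^n\le(2t)^n.
\]
Thus a maximal \(t\)-separated subset of \(\{\|x\|\le C\}\) has at least
\((4t)^{-n}\) points. Divide these points by \(2C\).

Let \(x,x'\) be traceless and self-adjoint of norm at most \(1/2\), and let
\(|\theta|\le\pi\). An eigenvalue \(\alpha\) of \(x\) and an eigenvalue
\(\beta\) of \(x'+\theta\) satisfy \(|\alpha-\beta|\le\pi+1\), so
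\(|e^{i\alpha}-e^{i\beta}|\ge\frac25|\alpha-\beta|\). Expanding in the two
spectral resolutions gives
\[
 \|e^{ix}-e^{i(x'+\theta)}\|_2\ge\tfrac25\|x-x'-\theta\|_2
 \ge\tfrac25\|x-x'\|_2 .
\]
The exponentials of the rescaled points are therefore
\(t/(5C)\)-separated. Take \(t=5C\delta\) and \(\gamma_0=1/(20C)\), and use
\(n\ge k^2/2\).
\end{proof}

\begin{corollary}\label{cor:pigeon}
Let \(m\ge1\), \(r,\varepsilon>0\), and
\(0<\delta<\gamma_0(1+2r/\varepsilon)^{-4m}\). Let
\(\Phi:U(k)\to M_k(\C)^m\) be any map with \(|\Phi(u)|_1\le r\) for all
\(u\). Then there are \(u,v\in U(k)\) with \(d(u,v)\ge\delta\) and
\(|\Phi(u)-\Phi(v)|_1<\varepsilon\).
\end{corollary}

\begin{proof}
Otherwise \(\Phi\) maps the set from Lemma~\ref{lem:pack} injectively onto
an \(\varepsilon\)-separated set. This contradicts \eqref{eq:volume} with
\(n=2mk^2\).
\end{proof}

We next count families of unitaries that cluster along a tree. For
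\(p\ge3\), choose \(D\ge1\) so that \(N=2^D\) satisfies
\(\log p\le N<2\log p\). Let \(I=\{0,1\}^D\). For distinct
\(\sigma,\omega\in I\), let \(h(\sigma,\omega)\) be the largest index at
which they differ, and put \(h(\sigma,\sigma)=0\). The classes of the
equivalence relation \(h(\sigma,\omega)\le h\) are the vertices of height
\(h\) in a binary tree with leaf set \(I\). Put
\begin{equation}\label{eq:delta}
 \delta_h=10\cdot2^h/\sqrt p,\qquad 0\le h\le D.
\end{equation}
A family \((u_\sigma)_{\sigma\in I}\) in \(U(k)\) is \emph{clustered} if
\(d(u_\sigma,u_\omega)\le2\delta_{h(\sigma,\omega)}\) for all
\(\sigma,\omega\). For each \(t>0\), fix a maximal \(t\)-separated subset
of \(U(k)\) and a Borel map \(\pi_t\) from \(U(k)\) to this subset with
\(d(u,\pi_tu)\le t\).

\begin{lemma}\label{lem:tree}
Let \(0<s\le1\) and \(t=s/\sqrt p\). As \((u_\sigma)\) ranges over the
clustered families, \((\pi_tu_\sigma)_{\sigma\in I}\) takes at most
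\(\exp(C_1Nk^2\log(2/s))\) values.
\end{lemma}

\begin{proof}
Choose a leaf \(\sigma\) below each vertex. If the vertex has height \(h\),
label it by \(\pi_{\delta_h}u_\sigma\). Since \(d\le2\),
Lemma~\ref{lem:pack} leaves at most
\((1+4/\delta_D)^{2k^2}\le p^{2k^2}\le e^{2Nk^2}\) choices at the root. The
label of a vertex of height \(h-1\) is within
\(\delta_{h-1}+2\delta_h+\delta_h=7\delta_{h-1}\) of the label of its
parent. This leaves at most \(15^{2k^2}\) choices at each of the fewer than
\(2N\) other vertices. Finally, \(\pi_tu_\sigma\) is within \(11/\sqrt p\)
of the label of the leaf \(\sigma\), which leaves at most
\((1+22/s)^{2k^2}\) choices for each leaf. Multiply these bounds.
\end{proof}

\section{The inner products of long words}\label{sec:words}
Let \(a,b\) be unitaries in a tracial von Neumann algebra \((A,\tau)\). For
\(w,w'\in A^W\), put
\[
 \langle w,w'\rangle=16^{-p}\sum_{g\in W}w_g^*w'_g\in A,\qquad
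 |w|_2=\tau(\langle w,w\rangle)^{1/2}.
\]
H\"older's inequality gives
\(\|\langle w,w'\rangle\|_1\le|w|_2|w'|_2\). Define
\[
 \cL(\zeta)=\tfrac14(a^*\zeta a+a\zeta a^*+b^*\zeta b+b\zeta b^*).
\]
We say that \((a,b)\) \emph{has a gap} in \(A\) if
\(\|\cL\zeta\|_2\le\frac9{10}\|\zeta\|_2\) whenever \(\tau(\zeta)=0\).

\begin{lemma}\label{lem:words}
Suppose that \((a,b)\) has a gap in \(A\). For \(u,v\in U(A)\), put
\(K=\langle f(u),f(v)\rangle\). Then
\begin{align}
 \|K\|_2&\le\exp\big(-p\,d(u,v)^2/120\big),\label{eq:decay}\\
 |f(u)-f(v)|_2&\le7\sqrt p\,d(u,v),\label{eq:lip}\\
 \|K-\tau(K)\|_2&\le110\sqrt{(\log p)/p}.\label{eq:scalar}
\end{align}
\end{lemma}

\begin{proof}
Multiplying \(v\) by a scalar, assume that \(r=\tau(u^*v)\ge0\). Put
\(d=d(u,v)\), \(\varepsilon=(1-r^2)^{1/2}\), and \(\kappa=9/10\). Since
\(d^2=2-2r\), we have \(d^2/2\le\varepsilon^2\le d^2\). The maps
\(T_1\zeta=u^*\zeta v\) and \(T_2\zeta=u\zeta v^*\) are unitary on
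\(L^2(A)\). If \(T\) is either of them, then \(T1-r\) and \(T^*1-r\) have
trace zero and norm \(\varepsilon\). Averaging over the letters
\(g_1,g_2,\ldots\) in this order gives
\[
 K=(T_2\cL T_1\cL)^p(1).
\]

Let \(\zeta=\alpha+\zeta_0\) be a unit vector, where
\(\alpha=\tau(\zeta)\). Then
\[
 |\tau(T_1\cL\zeta)|^2\le(r|\alpha|+\kappa\varepsilon\|\zeta_0\|_2)^2
 \le1-(1-\kappa^2)\varepsilon^2 .
\]
For every \(\eta\), the gap gives
\(\|\cL\eta\|_2^2\le\kappa^2\|\eta\|_2^2+(1-\kappa^2)|\tau(\eta)|^2\).
Taking \(\eta=T_1\cL\zeta\), we obtain
\[
 \|\cL T_1\cL\|^2\le1-(1-\kappa^2)^2\varepsilon^2\le e^{-d^2/60}.
\]
This proves \eqref{eq:decay}.

Put \(K_0=1\) and \(K_{i+1}=T\cL K_i\), where \(T\) alternates between
\(T_1\) and \(T_2\). Thus \(K=K_{2p}\). Write \(K_i=\alpha_i+\eta_i\) with
\(\alpha_i=\tau(K_i)\). Since \(|\alpha_i|\le1\),
\[
 \|\eta_{i+1}\|_2\le\varepsilon+\kappa\|\eta_i\|_2,\qquad
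 |\alpha_{i+1}-r\alpha_i|\le\kappa\varepsilon\|\eta_i\|_2 .
\]
By induction \(\|\eta_i\|_2\le10\varepsilon\), and hence
\(|\alpha_{i+1}-\alpha_i|\le(1-r)+9\varepsilon^2\le10d^2\). It follows that
\(|f(u)-f(v)|_2^2=2-2\Re\alpha_{2p}\le40pd^2\), which proves
\eqref{eq:lip}. For \eqref{eq:scalar}, use \(\|\eta_{2p}\|_2\le10d\) when
\(d^2\le120(\log p)/p\), and use \eqref{eq:decay} otherwise.
\end{proof}

\section{Two Gaussian estimates}\label{sec:gauss}
We use Gaussian concentration in the following form \cite{LT}. If \(\Phi\)
is an \(L\)-Lipschitz function of a standard real Gaussian vector, then
each of the events \(\pm(\Phi-\E\Phi)\ge y\) has probability at most
\(\exp(-y^2/2L^2)\). For a supremum of linear functionals, one may take
\(L^2\) to be their largest variance.

A \emph{Ginibre family} is a family \(c=(c_{j,g})\) of independent Ginibre
matrices. Let \((\xi_\sigma)_{\sigma\in I}\) be unit vectors in a real
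Euclidean space whose inner products \(\rho_{\sigma\omega}\) are
nonnegative. Using their coordinates as coefficients, form linear
combinations \(c^\sigma\) of independent Ginibre families. Each
\(c^\sigma\) is a Ginibre family, and \(c^\sigma,c^\omega\) have
correlation \(\rho_{\sigma\omega}\). For a deterministic family
\(w=(w_\sigma)_{\sigma\in I}\) with \(w_\sigma\in M_k(\C)^W\), put
\begin{equation}\label{eq:F}
 Z_{j,\sigma}=4^{-p}\sum_{g\in W}c^\sigma_{j,g}w_{\sigma,g},\qquad
 F(w)=\frac1{Nm}\sum_{j,\sigma}\|Z_{j,\sigma}\|_1,
\end{equation}
and
\[
 \Sigma(w)=\big(\rho_{\sigma\omega}\langle w_\sigma,w_\omega\rangle
 \big)_{\sigma,\omega}\in M_{Nk}(\C).
\]
The trace norm in \eqref{eq:F} is essential. It makes the fluctuations of
\(F(w)\) depend on the trace norms of the blocks of \(\Sigma(w)\), whose
operator norms we cannot control.

\begin{lemma}\label{lem:upper}
Suppose that \(|w_\sigma|_2\le\varepsilon\) and
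\(\sum_\omega\|\Sigma(w)_{\sigma\omega}\|_1\le V\) for every \(\sigma\),
where \(V>0\). Then, for \(y>0\),
\[
 \Prob\big(F(w)\ge\varepsilon+y\sqrt V\big)\le\exp(-Nmk^2y^2).
\]
\end{lemma}

\begin{proof}
Since \(\E\|Z_{j,\sigma}\|_2^2=|w_\sigma|_2^2\), we have
\(\E F(w)\le\varepsilon\). The variable \(F(w)\) is the supremum of
\((Nm)^{-1}\sum_{j,\sigma}\Re\tr(Z_{j,\sigma}\zeta_{j,\sigma})\) over all
contractions \(\zeta_{j,\sigma}\). The variance of this functional equals
\[
 \frac1{2k^2N^2m^2}\sum_{j}\sum_{\sigma,\omega}
 \tr\big(\zeta_{j,\sigma}^*\Sigma(w)_{\sigma\omega}\zeta_{j,\omega}\big)
 \le\frac V{2Nmk^2}.
\]
Gaussian concentration completes the proof.
\end{proof}

\begin{lemma}\label{lem:lower}
Suppose that at least a quarter of the eigenvalues of \(\Sigma(w)\) are at
least \(1/4\). Then
\[
 \Prob\big(F(w)\le1/20\big)\le\exp(-Nmk^2/200).
\]
\end{lemma}

\begin{proof}
Regard \(Z=(Z_{j,\sigma})\) as an \(mk\times Nk\) matrix, and write
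\(F(w)=\nu(Z)\), where \(\nu\) is the average of the trace norms of the
blocks. The rows of \(Z\) are independent circularly symmetric Gaussian
vectors with covariance \(\Sigma(w)/k\). Let \(P\) be the spectral
projection of \(\Sigma(w)\) for \([1/4,\infty)\). Since
\(\Sigma(w)\ge P/4\), the matrix \(Z\) has the law of \(\frac12XP+Z'\).
Here \(X\) has independent complex Gaussian entries of variance \(1/k\),
and \(Z'\) is independent of \(X\).

The \((j,\sigma)\) block of \(XP\) has the law of
\(GP_{\sigma\sigma}^{1/2}\) for a Ginibre matrix \(G\). Polar decomposition
gives
\(\|GP_{\sigma\sigma}^{1/2}\|_1\ge\tr(|G|P_{\sigma\sigma}^{1/2})\). By
unitary invariance, \(\E|G|\) is a scalar. This scalar is at least
\(2^{-1/2}\), by H\"older's inequality and the identities
\(\E\tr|G|^2=1\) and \(\E\tr|G|^4=2\). As
\(P_{\sigma\sigma}^{1/2}\ge P_{\sigma\sigma}\), we obtain
\[
 \E\,\nu(\tfrac12XP)\ge\tfrac12\cdot2^{-1/2}\cdot\tfrac14>0.088 .
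\]
Condition on \(Z'\). Convexity of \(\nu\) and symmetry of \(X\) show that
\(\nu(\frac12XP+Z')\) has conditional mean greater than \(0.088\). The norm
\(\nu\) is at most \((Nmk)^{-1/2}\) times the unnormalized Hilbert--Schmidt
norm. Thus \(\nu(\frac12XP+Z')\) has squared Lipschitz constant at most
\(1/(8Nmk^2)\) in the real standard Gaussian coordinates of \(X\). The
lemma follows because \(4(0.038)^2>1/200\).
\end{proof}

\section{Correlated copies of a unitary}\label{sec:copies}
Let \(M=Q*W^*(a,b,c)\) be as in Theorem~\ref{thm:sep}. Call \(u\in U(M)\)
\emph{tame} if \(u=e^{iP}\) for a self-adjoint \(*\)-polynomial \(P\) in
\(a,b,c\) and finitely many elements of \(Q\). Every unitary of \(M\) is an
\(L^2\)-limit of tame unitaries, by Kaplansky density. The maps \(H\) and
\(d\) are continuous for \(\|\cdot\|_2\). It therefore suffices to prove
Theorem~\ref{thm:sep} for tame unitaries.

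We first describe the matrix model. Fix one or two tame unitaries, and let
\(y\) be the finite tuple of elements of \(Q\) that they involve. Choose
uniformly bounded deterministic matrices \(y^{(k)}\) converging to \(y\) in
\(*\)-distribution along a sequence of sizes \(k\to\infty\). All limits
below are taken along this sequence, with every other parameter fixed. Let
\(a^{(k)},b^{(k)}\) be independent Haar unitaries, independent of all
Ginibre families. We use two known facts.

First, \(y^{(k)},a^{(k)},b^{(k)}\) and any finite number of independent
Ginibre matrices converge jointly in \(*\)-distribution, in probability, to
\(y\), two Haar unitaries, and circular elements, all \(*\)-free
\cite{Voi91,Voi98}, \cite[Section~5.4]{AGZ}. Their operator norms are
bounded by a constant with probability tending to one. Uniform polynomial
approximation extends this convergence to the traces, trace norms, and
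\(L^2\)-norms of expressions that also involve exponentials of self-adjoint
polynomials.

Second, the norm of \(\cL\) on the traceless matrices, formed from
\(a^{(k)},b^{(k)}\),tends to \(\sqrt3/2\) in probability \cite{Hastings}; see also \cite{BC}.
Hence \((a^{(k)},b^{(k)})\) has a gap with probability tending to one.

Given a Ginibre family \(c'\), let \(u(c')\in U(k)\) be obtained by
substituting \(y^{(k)}\), \(a^{(k)}\), \(b^{(k)}\), \(c'\) in the formula
for \(u\). Let \(H_{c'}\) be the map \eqref{eq:H} with coefficients
\(a^{(k)},b^{(k)},c'\). If \(c',c''\) are Ginibre families with correlation
\(\rho\in[0,1]\), then \(d(u(c'),u(c''))\) converges in probability to a
number \(\phi_u(\rho)\). This number is the distance between the values of
\(u\) at \(c\) and at \(\rho c+\sqrt{1-\rho^2}\,\tilde c\), where
\(\tilde c\) is a further free circular family. In particular,
\begin{equation}\label{eq:continuity}
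 \phi_u\text{ is continuous on }[0,1],\qquad\phi_u(1)=0.
\end{equation}
This is the property of unitaries in \(M\) that arbitrary unitary matrices
lack.

Let \(\phi:[0,1]\to[0,\infty)\) be continuous with \(\phi(1)=0\). Put
\(\rho_0=1\), \(\rho_{D+1}=0\), and
\[
 \rho_h=\max\big(\{0\}\cup\{\rho:\phi(\rho)\ge\delta_h\}\big),
 \qquad1\le h\le D.
\]
Then \(\rho_0\ge\rho_1\ge\cdots\ge\rho_D\), and for \(1\le h\le D\),
\begin{equation}\label{eq:clock}
 \phi(\rho_h)\le\delta_h,\qquad\text{with equality if }\rho_h>0 .
\end{equation}
Attach an independent Ginibre family to each vertex of the tree. Let
\(c^\sigma\) be the sum, over \(0\le h\le D\), of
\(\sqrt{\rho_h-\rho_{h+1}}\) times the family at the ancestor of \(\sigma\)
of height \(h\). We obtain families as in Section~\ref{sec:gauss}, with
\(\rho_{\sigma\omega}=\rho_{h(\sigma,\omega)}\). We call them \emph{the
copies associated with} \(\phi\), and write \(H^\sigma=H_{c^\sigma}\) and
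\(u_\sigma=u(c^\sigma)\).

\begin{proposition}\label{prop:discrete}
There are absolute constants \(R,C_2\) with the following property. Let
\(p\ge3\) and \(m\ge1\), and let \(u\in U(M)\) be tame. Then
\(|H(u)|_1\le R\). Moreover, for \(0<s\le1\), \(t=s/\sqrt p\), and a
Ginibre family \(c'\),
\begin{equation}\label{eq:discrete}
 \limsup_{k\to\infty}\,
 \E\,\big|H_{c'}(u(c'))-H_{c'}(\pi_tu(c'))\big|_1\le C_2s^{1/3}.
\end{equation}
\end{proposition}

\begin{proof}
Use the copies associated with \(\phi_u\). Call a family
\((x_\sigma)_{\sigma\in I}\) in \(U(k)\) \emph{spread} if it is clustered
and \(d(x_\sigma,x_\omega)\ge\delta_h/2\) whenever
\(h=h(\sigma,\omega)\ge1\) and \(\rho_h>0\). By \eqref{eq:clock}, the
family \((u_\sigma)\) is spread with probability tending to one. Condition
on a pair \((a^{(k)},b^{(k)})\) with a gap. We shall obtain estimates that
hold for all spread families at once.

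Let \((x_\sigma)\) be spread, and let \(t',t''\le1/\sqrt p\). If
\(h=h(\sigma,\omega)\ge1\) and \(\rho_h>0\), then
\(d(\pi_{t'}x_\sigma,\pi_{t''}x_\omega)\ge\delta_h/4\). By \eqref{eq:decay}
and \eqref{eq:delta},
\begin{equation}\label{eq:theta}
 \|\langle f(\pi_{t'}x_\sigma),f(\pi_{t''}x_\omega)\rangle\|_1
 \le\theta_h:=\exp(-4^h/20).
\end{equation}
If \(\rho_h=0\), the corresponding block of \(\Sigma\) vanishes. For a
given \(\sigma\), there are \(2^{h-1}\) leaves \(\omega\) with
\(h(\sigma,\omega)=h\).

For \(l\ge0\), put \(s_l=2^{-l}s\) and \(t_l=2^{-l}t\), and consider
\[
 w^l_\sigma=f(\pi_{t_l}x_\sigma)-f(\pi_{t_{l+1}}x_\sigma).
\]
By \eqref{eq:lip}, \(|w^l_\sigma|_2\le11s_l\). Together with
\eqref{eq:theta}, this gives
\[
 \|\Sigma(w^l)_{\sigma\omega}\|_1\le\min(121s_l^2,4\theta_h)
 \le22s_l\sqrt{\theta_h},\qquad h=h(\sigma,\omega)\ge1 .
\]
The series \(\sum_h2^{h-1}\sqrt{\theta_h}\) converges. Thus
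Lemma~\ref{lem:upper} applies to \(w^l\) with \(\varepsilon=11s_l\) and
\(V=C_3s_l\). By Lemma~\ref{lem:tree}, the spread families give at most
\(\exp(2C_1Nk^2\log(4/s_l))\) families \(w^l\). Take
\(y^2=(2C_1+1)\log(4/s_l)\) and apply a union bound. Outside an event of
probability at most \(\sum_{l\ge0}(s_l/4)^{k^2}\), every spread family
satisfies
\[
 F(w^l)\le11s_l+\sqrt{C_3(2C_1+1)s_l\log(4/s_l)}\le C_4s_l^{1/3}
 \qquad(l\ge0).
\]
The exceptional probability tends to zero. Since \(H^\sigma\) is continuous
for \(d\), summation over \(l\) shows that
\begin{equation}\label{eq:average}
 \frac1N\sum_\sigma|H^\sigma(u_\sigma)-H^\sigma(\pi_tu_\sigma)|_1
 \le C_2s^{1/3}
\end{equation}
with probability tending to one. Each summand has the law of the variable
in \eqref{eq:discrete}. It is at most
\(2\sum_{j,g}\|c^\sigma_{j,g}\|_2\), whose second moment is bounded in
\(k\). Taking expectations proves \eqref{eq:discrete}.

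Now put \(t=1/\sqrt p\) and \(w_\sigma=f(\pi_tx_\sigma)\). By
\eqref{eq:theta}, Lemma~\ref{lem:upper} applies with \(\varepsilon=1\) and
\(V=1+\sum_{h\ge1}2^{h-1}\theta_h\). Taking \(y^2=C_1+1\) and using
Lemma~\ref{lem:tree}, we find that \(F(w)\le C_5\) for all spread families,
with probability tending to one. Combine this with \eqref{eq:average} for
\(s=1\). The average of the variables \(|H^\sigma(u_\sigma)|_1\) is then at
most \(R=C_5+C_2\), with probability tending to one. Each of these
variables converges in probability to \(|H(u)|_1\), so \(|H(u)|_1\le R\).
\end{proof}

\section{Separation in the von Neumann algebra}\label{sec:sep}
The copies of two unitaries need not move at the same rate.
Estimate~\eqref{eq:discrete} involves only one Ginibre family, however, so
it can be used with any tree of correlations. We now choose the tree
according to whichever unitary has moved farther.

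\begin{proof}[Proof of Theorem~\ref{thm:sep}]
Part (i) follows from Proposition~\ref{prop:discrete}. For (ii), fix
\(0<s\le10^{-3}\) with \(C_2s^{1/3}\le1/400\). Choose \(m_0\) and
\(p_0\ge3\) so that
\begin{equation}\label{eq:constants}
 m_0>400C_1\log(2/s),\qquad
 440\sqrt{2(\log p)^2/p}\le1/100\quad(p\ge p_0).
\end{equation}
Let \(m\ge m_0\) and \(p\ge p_0\), and put \(t=s/\sqrt p\). Let \(u,v\) be
tame with \(d(u,v)>2\delta_1=40/\sqrt p\). Use the copies associated with
\(\phi=\max(\phi_u,\phi_v)\). By \eqref{eq:clock}, both \((u_\sigma)\) and
\((v_\sigma)\) are clustered with probability tending to one. Put
\[
 w_\sigma=f(u_\sigma)-f(v_\sigma),\qquad
 w'_\sigma=f(\pi_tu_\sigma)-f(\pi_tv_\sigma).
\]

We claim that, with probability tending to one, at least a quarter of the
eigenvalues of \(\Sigma(w')\) are at least \(1/4\). The trace of the block
\(\Sigma(w)_{\sigma\omega}\) converges in probability. The law of the pair
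\((c^\sigma,c^\omega)\) depends only on \(h=h(\sigma,\omega)\), so we may
denote the limit by \(\lambda_h\). Let
\(\Sigma_0=(\lambda_{h(\sigma,\omega)})\in M_N(\C)\), a self-adjoint
matrix. If \(h(\sigma,\omega)=1\), then every other leaf has the same
height relative to \(\sigma\) and to \(\omega\). Hence
\(e_\sigma-e_\omega\) is an eigenvector of \(\Sigma_0\) with eigenvalue
\(\lambda_0-\lambda_1\). This gives \(N/2\) independent eigenvectors.

Put \(\theta=\exp(-p\delta_1^2/120)=e^{-10/3}<1/20\). Estimate
\eqref{eq:decay} gives \(\lambda_0\ge2-2\theta\). If \(\rho_1=0\), then
\(\lambda_1=0\). Otherwise \(\phi(\rho_1)=\delta_1\). In that case, when
\(h(\sigma,\omega)=1\), the limits of \(d(u_\sigma,u_\omega)\) and
\(d(v_\sigma,v_\omega)\) are at most \(\delta_1\), and one of them equals
\(\delta_1\). By the triangle inequality, the limits of
\(d(u_\sigma,v_\omega)\) and \(d(v_\sigma,u_\omega)\) are at least
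\(\delta_1\). Thus \eqref{eq:decay} bounds three of the four terms of
\(\tr\langle w_\sigma,w_\omega\rangle\) by \(\theta\) in the limit, and
\(|\lambda_1|\le1+3\theta\). In both cases
\[
 \lambda_0-\lambda_1\ge1-5\theta\ge3/4 .
\]

By \eqref{eq:scalar}, each block of \(\Sigma(w)\) is within
\(440\sqrt{(\log p)/p}\) of its trace in \(\|\cdot\|_2\), provided that
\((a^{(k)},b^{(k)})\) has a gap. Since \(N<2\log p\), the choice
\eqref{eq:constants} gives
\[
 \|\Sigma(w)-\Sigma_0\otimes1\|_2\le1/50
\]
with probability tending to one, for the normalized trace on
\(M_{Nk}(\C)\). By the Hoffman--Wielandt inequality \cite{Bhatia}, the
proportion of eigenvalues of \(\Sigma(w)\) that are at least \(1/2\) is
then at least \(1/2-16/2500>0.49\).

Write \(\Sigma(w)=T(w)^*T(w)\), where the block column of \(T(w)\) with
index \(\sigma\) is \(\xi_\sigma\otimes(4^{-p}w_{\sigma,g})_g\). By
\eqref{eq:lip},
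\[
 \frac1{Nk}\|T(w)-T(w')\|_{\mathrm{HS}}^2
 =\frac1N\sum_\sigma|w_\sigma-w'_\sigma|_2^2\le(14s)^2 .
\]
Mirsky's inequality \cite{Bhatia} bounds the mean square difference of the
ordered singular values by the same quantity. A singular value that falls
from \(2^{-1/2}\) or more to below \(1/2\) moves by more than \(1/5\). The
proportion of such singular values is at most \(25(14s)^2<0.01\). This
proves the claim.

Condition on \((a^{(k)},b^{(k)})\). By Lemma~\ref{lem:tree}, pairs of
clustered families give at most \(\exp(2C_1Nk^2\log(2/s))\) possible values
of \(w'\). Apply Lemma~\ref{lem:lower} to each of these deterministic
values that satisfies its hypothesis. The union bound gives a failure
probability of at most
\[
 \exp\big(Nk^2(2C_1\log(2/s)-m/200)\big),
\]
which tends to zero by \eqref{eq:constants}. In view of the claim,
\begin{equation}\label{eq:netbound}
 \frac1N\sum_\sigma|H^\sigma(\pi_tu_\sigma)-H^\sigma(\pi_tv_\sigma)|_1>1/20
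\end{equation}
with probability tending to one.

By \eqref{eq:discrete}, the expectation of
\[
 \frac1N\sum_\sigma\Big(|H^\sigma(u_\sigma)-H^\sigma(\pi_tu_\sigma)|_1
   +|H^\sigma(v_\sigma)-H^\sigma(\pi_tv_\sigma)|_1\Big)
\]
is at most \(1/200+o(1)\). By Markov's inequality this variable is at most
\(1/50\) with probability at least \(3/4-o(1)\). Together with
\eqref{eq:netbound}, this gives
\[
 \frac1N\sum_\sigma|H^\sigma(u_\sigma)-H^\sigma(v_\sigma)|_1\ge3/100
\]
with probability at least \(3/4-o(1)\). The left-hand side converges in
probability to \(|H(u)-H(v)|_1\). This proves (ii).
\end{proof}

\begin{example}
The scale \(p^{-1/2}\) in Theorem~\ref{thm:sep} has the optimal order. The
pair \((a,b)\) has a gap in \(W^*(a,b)\), as one sees by passing to the
limit from the matrix model. For unitaries \(u,v\in W^*(a,b)\), freeness of
the circular family and \eqref{eq:lip} give
\[
 |H(u)-H(v)|_1\le|f(u)-f(v)|_2\le7\sqrt p\,d(u,v).
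\]
\end{example}

\section{Existential embeddings}\label{sec:exist}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put \(m=m_0\). Fix \(p\ge p_0\) so large that \(\delta=50/\sqrt p\)
satisfies the hypothesis of Corollary~\ref{cor:pigeon} with \(r=2R\) and
\(\varepsilon=1/50\). For every \(k\ge2\) and every choice of coefficients
\(a,b,c\) in \(M_k(\C)\), that corollary gives one of the following
alternatives.
\begin{enumerate}
\item[(A)] There is a unitary \(u\) with \(|H(u)|_1\ge2R\).
\item[(B)] There are unitaries \(u,v\) with \(d(u,v)\ge\delta\) and
\(|H(u)-H(v)|_1\le1/50\).
\end{enumerate}
One of (A) and (B) also holds for every choice of coefficients in a
\(\mathrm{II}_1\) matrix ultraproduct. Indeed, lift \(a,b\) to unitaries
and \(c\) to bounded families of matrices. One alternative holds along the
ultrafilter, and its witnesses define unitaries in the ultraproduct.

Suppose that \(M\subset\cM\) is existential, with \(\cM\) pseudomatricial.
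The diagonal embedding into an ultrapower is existential, and so is a
composition of existential embeddings. We may therefore assume that
\(\cM\) is a matrix ultraproduct. Put \(r_0=2+2m\cdot16^p\). There is a
nonzero projection \(e\in M\) such that
\[
 eMe\cong Q*L(\F_{r_0})
\]
for some tracial von Neumann algebra \(Q\). For \(L(\F_\infty)\), take
\(e=1\). In the other cases take \(\tau(e)=1/j\) for a large integer \(j\),
and use the compression formulas \cite{VDN,DR}
\[
 L(\F_n)^{1/j}\cong L(\F_{1+j^2(n-1)}),\qquad
 (Q_1*Q_2)^{1/j}\cong Q_1^{1/j}*Q_2^{1/j}*L(\F_{j^2-1}).
\]
The corner \(e\cM e\) is again a \(\mathrm{II}_1\) matrix ultraproduct, so
finite tuples in \(Q\) admit matricial microstates. Choose generators
\(a,b,c\) of \(L(\F_{r_0})\) as in Theorem~\ref{thm:sep}.

For these coefficients, (A) or (B) holds in \(e\cM e\). Let \(u,v\) be the
witnesses, with \(v=u\) in case (A). Since the inclusion is existential,
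there are contractions \(u_n,v_n\in M\) such that
\[
 (e,a,b,c,u_n,v_n)\longrightarrow(e,a,b,c,u,v)
\]
in \(*\)-distribution. In particular, \(\|u_n-eu_ne\|_2\to0\) and
\(\|u_n^*u_n-e\|_2\to0\), and likewise for \(v_n\). By polar decomposition
we may take \(u_n,v_n\) to be unitaries of \(eMe\). Then \(|H(u_n)|_1\),
\(d(u_n,v_n)\), and \(|H(u_n)-H(v_n)|_1\) converge to the corresponding
quantities for \(u,v\). In case (A) this contradicts
Theorem~\ref{thm:sep}(i). In case (B) it contradicts
Theorem~\ref{thm:sep}(ii), since \(\delta>40/\sqrt p\) and \(1/50<1/40\).
\end{proof}

The two alternatives form a single \(\forall\exists\)-sentence of the
continuous logic of tracial von Neumann algebras \cite{FHS}, namely
\[
 \sup_{a,b,c}\,\inf_{u,v}\,\min\Big\{(2R-|H(u)|_1)_+,\
 (\delta-d(u,v))_++\big(|H(u)-H(v)|_1-\tfrac1{50}\big)_+\Big\}.
\]
Here \(a,b,u,v\) are unitary and \(\|c_{j,g}\|\le2\). Its value is zero in
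\(M_k(\C)\) for every \(k\ge2\). By Theorem~\ref{thm:sep}, its value in
\(L(\F_\infty)\) is at least \(\min(R,10/\sqrt p,1/200)\). The recent
isomorphism of the free group factors \cite{OpenAI,Shlyakhtenko}, which we
have not used above, gives the same bound in every \(L(\F_n)\).

\section{An estimate for maxima of random polynomials}\label{sec:glass}
\begin{proof}[Proof of Theorem~\ref{thm:glass}]
The bound in \(M\) follows from Theorem~\ref{thm:sep}(i), because
\(\Re\tau(H(u))\le\|H(u)\|_1\).

For the matrix bound, condition on a pair \((a^{(k)},b^{(k)})\) with a gap.
Let \(p\) be so large that \(\delta_1=20/\sqrt p\le\gamma_0\).
Lemma~\ref{lem:pack} gives a \(\delta_1\)-separated set
\(\mathcal S\subset U(k)\) with
\[
 \log|\mathcal S|\ge\tfrac12k^2\log(\gamma_0\sqrt p/20).
\]
The variables \(G_u=\Re\tr H^{(k)}(u)\) form a centered Gaussian process,
and each has variance \(1/(2k^2)\). For distinct \(u,v\in\mathcal S\),
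estimate \eqref{eq:decay} gives
\[
 \E(G_u-G_v)^2=\frac{|f(u)-f(v)|_2^2}{2k^2}
 \ge\frac{2-2e^{-10/3}}{2k^2}\ge\frac1{2k^2}.
\]
By Sudakov's minoration \cite{LT}, there is an absolute constant
\(\gamma>0\) such that \(\E\max_{u\in\mathcal S}G_u\ge2\gamma\sqrt{\log p}\)
for all large \(p\). Gaussian concentration shows that this maximum is less
than \(\gamma\sqrt{\log p}\) with conditional probability at most
\(\exp(-\gamma^2k^2\log p)\). Since the gap holds with probability tending
to one, the theorem follows.
\end{proof}

\begin{thebibliography}{99}
\raggedright

\bibitem{AGZ}
G.~W. Anderson, A. Guionnet, and O. Zeitouni, \emph{An introduction to
random matrices}, Cambridge Stud. Adv. Math., vol.~118, Cambridge Univ.
Press, Cambridge, 2010.

\bibitem{Bhatia}
R. Bhatia, \emph{Matrix analysis}, Grad. Texts in Math., vol.~169,
Springer-Verlag, New York, 1997.

\bibitem{BC}
C. Bordenave and B. Collins, \emph{Strong asymptotic freeness for
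independent uniform variables on compact groups associated to nontrivial
representations}, Invent. Math. \textbf{237} (2024), 221--273.

\bibitem{DR}
K. Dykema and F. R\u adulescu, \emph{Compressions of free products of von
Neumann algebras}, Math. Ann. \textbf{316} (2000), 61--82.

\bibitem{FHS}
I. Farah, B. Hart, and D. Sherman, \emph{Model theory of operator algebras
III: elementary equivalence and \(\mathrm{II}_1\) factors}, Bull. Lond.
Math. Soc. \textbf{46} (2014), 609--628.

\bibitem{GK}
D. Gamarnik and E.~C. K{\i}z{\i}lda\u g, \emph{Algorithmic obstructions in
the random number partitioning problem}, Ann. Appl. Probab. \textbf{33}
(2023), 5497--5563.

\bibitem{GS}
D. Gamarnik and M. Sudan, \emph{Limits of local algorithms over sparse
random graphs}, Ann. Probab. \textbf{45} (2017), 2353--2376.

\bibitem{Hastings}
M.~B. Hastings, \emph{Random unitaries give quantum expanders}, Phys. Rev.
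A \textbf{76} (2007), 032315.

\bibitem{HLS}
H. Hatami, L. Lov\'asz, and B. Szegedy, \emph{Limits of locally--globally
convergent graph sequences}, Geom. Funct. Anal. \textbf{24} (2014),
269--296.

\bibitem{Hayes}
B. Hayes, \emph{A random matrix approach to the Peterson--Thom conjecture},
Indiana Univ. Math. J. \textbf{71} (2022), 1243--1297.

\bibitem{HJK}
B. Hayes, D. Jekel, and S. Kunnawalkam Elayavalli, \emph{Questions on the
structure of random embeddings of \(L(\F_2)\)}, preprint, 2026,
arXiv:2606.02985.

\bibitem{HS}
B. Huang and M. Sellke, \emph{Tight Lipschitz hardness for optimizing mean
field spin glasses}, Comm. Pure Appl. Math. \textbf{78} (2025), 60--119.

\bibitem{HKSY}
J. Huang, K. Kudaybergenov, F. Sukochev, and B. Yan, \emph{Algebraic
derivations and the first \(L^2\)-cohomology of free group factors},
preprint, November 2026.

\bibitem{JL}
W.~B. Johnson and J. Lindenstrauss, \emph{Extensions of Lipschitz mappings
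into a Hilbert space}, Contemp. Math. \textbf{26} (1984), 189--206.

\bibitem{LT}
M. Ledoux and M. Talagrand, \emph{Probability in Banach spaces}, Ergeb.
Math. Grenzgeb. (3), vol.~23, Springer-Verlag, Berlin, 1991.

\bibitem{OpenAI}
OpenAI, \emph{An isomorphism of the free group factors}, preprint,
September 2026.

\bibitem{Peterson}
J. Peterson, \emph{On ultraproduct approximations and property (T)
factors}, preprint, 2026, arXiv:2605.16669.

\bibitem{RV}
M. Rahman and B. Vir\'ag, \emph{Local algorithms for independent sets are
half-optimal}, Ann. Probab. \textbf{45} (2017), 1543--1577.

\bibitem{Shlyakhtenko}
D. Shlyakhtenko, \emph{On the isomorphism of semicircular algebras},
preprint, 2026, arXiv:2610.19590.

\bibitem{Voi91}
D. Voiculescu, \emph{Limit laws for random matrices and free products},
Invent. Math. \textbf{104} (1991), 201--220.

\bibitem{Voi96}
D. Voiculescu, \emph{The analogues of entropy and of Fisher's information
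measure in free probability theory III: the absence of Cartan subalgebras},
Geom. Funct. Anal. \textbf{6} (1996), 172--199.

\bibitem{Voi98}
D. Voiculescu, \emph{A strengthened asymptotic freeness result for random
matrices with applications to free entropy}, Int. Math. Res. Not. (1998),
no.~1, 41--63.

\bibitem{VDN}
D. Voiculescu, K. Dykema, and A. Nica, \emph{Free random variables}, CRM
Monogr. Ser., vol.~1, Amer. Math. Soc., Providence, RI, 1992.

\end{thebibliography}
\end{document}
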